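\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathcal S}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\renewcommand{\P}{\operatorname{\mathbf P}}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arcosh}{arcosh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spiked random matrices and the optimality\\ of conjugate gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

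\begin{document}
\maketitle

\begin{abstract}
The conjugate gradient method solves an $n\times n$ positive definite system of large condition number $\kappa$ to accuracy $\e$ with about $\min\{n,\frac12\sqrt\kappa\log(1/\e)\}$ matrix-vector products. We show that no adaptive or randomized algorithm does asymptotically better, in any dimension. This determines the matrix-vector complexity of the problem, leading constant included, uniformly in $n$ and $\kappa$. Earlier lower bounds for randomized algorithms either required a much larger dimension or lost logarithmic factors. We also prove that the Lanczos method is optimal for computing an extreme eigenvector to high accuracy. The proof compares the Jacobi orthogonal ensemble with a rank one spiked version of it. After a Householder reduction steered by the algorithm, everything the algorithm has seen enters only through a boundary condition. Monotonicity in this boundary condition bounds the likelihood ratio by a quotient of Legendre polynomials.
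\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \textbf{conjugate gradient method} of Hestenes and Stiefel (1952) is the standard way to solve a large positive definite system $Ax=b$. It touches the $n\times n$ matrix $A$ only through \textbf{matrix-vector products} $v\mapsto Av$, and in exact arithmetic it comes with two guarantees. It terminates after at most $n$ products. Also, if the spectrum of $A$ lies in $[1,\kappa]$, then $t$ products reduce the error by a factor $2e^{-t\theta}$, where
\begin{equation}\label{theta}
\theta=\theta(\kappa)=\log\frac{\sqrt\kappa+1}{\sqrt\kappa-1}
\end{equation}
is asymptotic to $2/\sqrt\kappa$ for large $\kappa$ (see Greenbaum 1997). Accuracy $\e$ therefore costs about $\min\{n,\theta^{-1}\log(1/\e)\}$ products.

Among methods confined to the \textbf{Krylov space} spanned by $b,Ab,A^2b,\dots$, the rate $e^{-t\theta}$ cannot be improved; this is Chebyshev's extremal problem. A general algorithm is under no such constraint. It may multiply by random vectors, learn part of the matrix, and use what it has learned as a preconditioner. The question of whether this freedom helps goes back to Nemirovsky and Yudin (1983) and Traub and Wo\'zniakowski (1984). For \emph{deterministic} algorithms it is answered by a resisting oracle, which builds the matrix in response to the queries (see also Chou 1987, Nemirovsky 1992). That construction needs a dimension of about twice the number of products, and it does not apply to randomized algorithms.

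The randomized case has been taken up more recently. Simchowitz (2018) proved that order $\sqrt\kappa$ products are needed when $n$ is a large power of $\kappa$, by planting a spike in a Wigner matrix. Braverman, Hazan, Simchowitz and Woodworth (2020) (\textbf{BHSW}) reached the natural dimension $n\asymp\sqrt\kappa$ using Wishart matrices. Their bound loses logarithmic factors and does not capture the dependence on $\e$; Wu and Fang (2026) have a bound of this type for indefinite systems. Building on Chewi et al.\ (2024), Derezi\'nski, Epperly and Meyer (2026) (\textbf{DEM}) obtained the lower bound $(\frac14-o(1))\sqrt\kappa\log(1/\e)$. This is half the cost of conjugate gradients, and their matrices have dimension polynomial in $\kappa$ and $1/\e$. Shamir (2026) gave a short proof of a bound of the same order, again with the dimension unrestricted.

These results leave open the complexity in a \emph{given} dimension. The most delicate case is the one where the two guarantees of conjugate gradients are comparable. The algorithm then sees a fixed fraction of the matrix, possibly most of it, and one might expect some combination of sketching and iteration to beat both. We show that none does.

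The method has a parallel in work of Bloemendal and Vir\'ag (2013) (\textbf{BV}) on the largest eigenvalue of a \textbf{rank one spiked} random matrix. Following Trotter (1984), they reduce the matrix by Householder reflections. They observe that the reduction leaves the bulk of the model as it was and confines the perturbation to a \emph{boundary condition}, on which the spectrum depends monotonically. Here we let the algorithm choose the reflections. For a suitable ensemble the unexplored part of the matrix is a smaller copy of the same ensemble, and the explored part acts on it as a matrix-valued boundary condition. Whatever the algorithm does, this boundary condition only makes more room for a hidden spike. So the algorithm can never rule out, with very high confidence, that the matrix has an eigenvalue at zero. An accurate solution of $Ax=b$ would do just that.

The precise model is as follows. An \textbf{algorithm with $t$ products} receives $b$ and a random seed, chooses \textbf{queries} $v_1,\dots,v_t\in\R^n$ one at a time, is told $Av_j$ after each choice, and returns a vector $x$. Each query, and the output, is an arbitrary measurable function of the seed, $b$ and the preceding answers. We use either of the usual criteria for success,
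\begin{equation}\label{success}
\norm{x-A^{-1}b}_A\le\e\norm{A^{-1}b}_A\qquad\text{or}\qquad\norm{b-Ax}\le\e\norm b,
\end{equation}
where $\norm v_A^2=\ip{v,Av}$. We call these the \textbf{energy} and \textbf{residual criteria}. Fix one of them. The \textbf{matrix-vector complexity} $Q(n,\kappa,\e)$ is the least $t$ for which some algorithm with $t$ products succeeds with probability at least $2/3$ for every $b$ and every real symmetric $n\times n$ matrix $A$ with spectrum in $[1,\kappa]$.

Our main result assumes no relation among the three parameters.

\begin{theorem}\label{t.main}
Let $n\ge1$, $\kappa>1$ and $\Lambda=\log(1/\e)>4$. Put $N=\min\{n,\Lambda/\theta\}$ with $\theta$ as in \eqref{theta}. For either criterion in \eqref{success},
\[
\Bigl(1-\frac{3\log\Lambda+2}{\Lambda}\Bigr)N-3\;\le\;Q(n,\kappa,\e)\;\le\;\Bigl(1+\frac{\log2}{\Lambda}\Bigr)N+1 .
\]
In particular $Q(n,\kappa,\e)/N\to1$ whenever $\e\to0$ and $N\to\infty$.
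\end{theorem}

\begin{remark}
The upper bound is the classical one, attained by conjugate gradients for the energy criterion and by the minimal residual method for the other. As far as we know, the lower bound is new even for deterministic algorithms once $N$ exceeds $n/2$.
\end{remark}

\begin{remark}
For $f(x)=\frac12\ip{x,Ax}-\ip{b,x}$ we have $f(x)-\min f=\frac12\norm{x-A^{-1}b}_A^2$, and one product gives both $f$ and $\nabla f$ at a point. The lower bound therefore applies to every randomized first-order method that reduces the optimality gap of smooth, strongly convex functions on $\R^n$ by a factor $\e^2$.
\end{remark}

The hard input is simply a matrix drawn uniformly from all admissible ones. For it the probability of success decays exponentially as products are withheld.

\begin{theorem}\label{t.avg}
Let $A$ be uniformly distributed on the set of real symmetric $n\times n$ matrices with spectrum in $[1,\kappa]$, and fix $b\ne0$. Let $x$ be the output of any algorithm with $t\le n-2$ products. Then for all $\e>0$,
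\[
\P\bigl(\norm{b-Ax}\le\e\norm b\bigr)\;\le\;\sqrt n\,\Bigl(\frac n{n-t-1}\Bigr)^2e^{(t+1)\theta}\,\e .
\]
\end{theorem}

\begin{remark}
Taking $t=n-2$ shows that $n-1$ products are necessary for the residual criterion as soon as $\e<\frac23n^{-5/2}e^{-n\theta}$. On the other hand $n-2$ products suffice if $\e\ge2e^{-(n-2)\theta}$. The accuracy at which one must read essentially the whole matrix is thus located up to a factor of order $n^{5/2}e^{2\theta}$.
\end{remark}

Both theorems follow from a general comparison between the spiked and unspiked ensembles, Theorem~\ref{t.comp} in Section~\ref{s.2}. It bounds the likelihood ratio for every outcome of every algorithm, and we apply it in Section~\ref{s.3}. That adaptive queries leave a tractable conditional law is also the starting point of BHSW, and of Dorn et al.\ (2026) for function value queries; both work with Wishart matrices. The spike plays a different role here than in Simchowitz (2018), since the spiked matrix is never the input and serves only for comparison.

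The same approach applies to eigenvectors. Let $\theta>0$, and consider symmetric matrices whose lowest eigenvalue is at most $-\cosh\theta$ and whose other eigenvalues lie in $[-1,1]$. Let $Q_{\mathrm{eig}}(n,\theta,\e)$ be the least number of products with which an algorithm can find, for each such matrix and with probability at least $2/3$, a unit vector whose angle with the lowest eigenvector has sine at most $\e$. The \textbf{Lanczos method} converges at the rate $e^{-t\theta}$ (Saad 1980, Kuczy\'nski and Wo\'zniakowski 1992). Lower bounds of order $\theta^{-1}\log n$ for large $n$ are due to Simchowitz, El Alaoui and Recht (2018); see also Bakshi and Narayanan (2023). We obtain the sharp dependence on the accuracy.

\begin{theorem}\label{t.eig}
Let $n\ge2$, $\theta>0$ and $\Lambda=\log(1/\e)>4$, and put $N=\min\{n,\Lambda/\theta\}$. Then
\[
\Bigl(1-\frac{5\log n+8}{\Lambda}\Bigr)N-2\;\le\;Q_{\mathrm{eig}}(n,\theta,\e)\;\le\;\Bigl(1+\frac{\log(6\sqrt n)}{\Lambda}\Bigr)N+1 .
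\]
In particular $Q_{\mathrm{eig}}(n,\theta,\e)/N\to1$ whenever $\Lambda/\log n\to\infty$ and $N\to\infty$.
\end{theorem}

The proof, in Section~\ref{s.4}, hides a second spike next to the first and appeals to level repulsion.

Some questions remain. We do not know whether the term $\log\Lambda$ in Theorem~\ref{t.main} is needed. Our argument also requires the origin to lie outside the convex hull of the spectrum. It therefore says nothing new about indefinite or nonsymmetric systems, for which the upper and lower bounds in DEM differ by a factor of four.

\section{The transcript of a spiked ensemble}\label{s.2}

The aim of this section is Theorem~\ref{t.comp}. We first compute the volumes of the two ensembles, then reduce the matrix along the queries of an algorithm, and finally compare what is left.

\subsection{Matrix model and volumes}

Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices. Write $\abs{\,\cdot\,}$ for Lebesgue measure on it, which is invariant under orthogonal conjugation. Eigenvalues are listed as $\lambda_1\le\dots\le\lambda_n$. The symbols $\prec,\preceq$ refer to the positive definite order, and a scalar stands for that multiple of the identity. For $\gamma>1$ and $\delta>0$ put
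\begin{align*}
\Omega_n&=\{X\in\Sym_n:\ -1\prec X\prec1\},\\
\Omega_n'&=\{X\in\Sym_n:\ -\gamma-\delta<\lambda_1<-\gamma,\ \ -1<\lambda_i<1\text{ for }i\ge2\}.
\end{align*}
The uniform law $\P$ on $\Omega_n$ is a \textbf{Jacobi orthogonal ensemble}. We call the uniform law $\P'$ on $\Omega_n'$ the \textbf{spiked ensemble}. The same symbols will cover the independent seed of an algorithm.

We need two classical facts. Write $\Delta(\lambda)=\prod_{i<j}\abs{\lambda_j-\lambda_i}$, and let $L_n$ be the Legendre polynomial with $L_n(1)=1$.

\begin{fact}\label{f.weyl}
In the coordinates $X=U\operatorname{diag}(\lambda_1,\dots,\lambda_n)U^{T}$, Lebesgue measure on $\Sym_n$ is $c_n\Delta(\lambda)\,d\lambda\,dU$. Here $\lambda_1<\dots<\lambda_n$, $dU$ is Haar probability measure on the orthogonal group, and $c_n>0$ is a constant.
\end{fact}

\begin{fact}\label{f.leg}
Let $n\ge1$.
\begin{enumerate}[(i)]
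\item The polynomial $z\mapsto\int_{[-1,1]^{n-1}}\prod_i(z+x_i)\,\Delta(x)\,dx$ is a constant multiple of $L_n'(z)$.
\item For $\vartheta\ge0$, with $\psi(\phi)=\cosh\vartheta+\sinh\vartheta\cos\phi$,
\[
L_n(\cosh\vartheta)=\frac1\pi\int_0^\pi\psi^n\,d\phi,\qquad
L_n'(\cosh\vartheta)=\frac{n(n+1)}\pi\int_0^\pi\psi^{n-1}\sin^2\phi\,d\phi .
\]
\end{enumerate}
\end{fact}

The first is Weyl's integration formula (Anderson, Guionnet and Zeitouni 2010, Section 4.1). Part (i) of the second is the case of Aomoto's (1987) formula that yields the Jacobi polynomial $P^{(1,1)}_{n-1}$, which is proportional to $L_n'$. Part (ii) is Laplace's integral and its ultraspherical version (Szeg\H o 1975, Chapter 4). Since $0<\psi\le e^\vartheta$, it gives
\begin{equation}\label{legbound}
L_n(\cosh\vartheta)\le e^{n\vartheta},\qquad
L_n'(\cosh\vartheta)\le\Bigl(\frac nd\Bigr)^2e^{(n-d)\vartheta}L_d'(\cosh\vartheta)\quad\text{for }1\le d\le n.
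\end{equation}

\begin{lemma}\label{l.vol}
We have $\abs{\Omega_n'}=\frac12\bigl(L_n(\gamma+\delta)-L_n(\gamma)\bigr)\abs{\Omega_n}$.
\end{lemma}

\begin{proof}
By Fact~\ref{f.weyl}, $\abs{\Omega_n'}=\int_\gamma^{\gamma+\delta}h(z)\,dz$, where
\[
h(z)=c_n\int_{-1<\lambda_2<\dots<\lambda_n<1}\ \prod_{i\ge2}(z+\lambda_i)\,\Delta(\lambda_2,\dots,\lambda_n)\,d\lambda_2\cdots d\lambda_n .
\]
By Fact~\ref{f.leg}(i), $h$ is a multiple of $L_n'$. To find the multiple, consider the part of $\Omega_n$ where $\lambda_1\le-1+s$. By Fact~\ref{f.weyl} its volume is $s\,h(1)+o(s)$ as $s\downarrow0$. Its complement in $\Omega_n$ is a translate of $(1-s/2)\Omega_n$, so the same volume equals $\bigl(1-(1-s/2)^{n(n+1)/2}\bigr)\abs{\Omega_n}$. Hence $h(1)=\frac14n(n+1)\abs{\Omega_n}=\frac12L_n'(1)\abs{\Omega_n}$.
\end{proof}

\subsection{Reduction to block form}

Consider an algorithm that makes $t<n$ queries to $X\in\Sym_n$. Fix its seed and its input vector, and put $d=n-t$. The algorithm may be run on any symmetric matrix, whether or not it satisfies the promise on the spectrum.

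\begin{lemma}\label{l.house}
There is a Borel bijection $X\mapsto(\tau,M)$ from $\Sym_n$ onto the product of a Euclidean space and $\Sym_d$ that preserves Lebesgue measure and has the following properties. We have
\begin{equation}\label{block}
X=O\begin{bmatrix}H&B^T\\B&M\end{bmatrix}O^T,
\end{equation}
where $H\in\Sym_t$, the $d\times t$ matrix $B$ and the orthogonal matrix $O$ are functions of $\tau$. The queries and answers are functions of $\tau$, and the queries lie in the span of the first $t$ columns of $O$.
\end{lemma}

\begin{proof}
We use induction on $t$, starting from $O=1$ and $M=X$. Suppose the statement holds after $j$ queries. The next query $v$ is a function of $\tau$. Let $v'\in\R^{n-j}$ consist of the last $n-j$ coordinates of $O^Tv$. Let $U$ be a Householder reflection, chosen as a Borel function of $v'$, that takes $v'$ to a multiple of the first coordinate vector. Replace $O$, $B$, $M$ with $O(1\oplus U)$, $UB$, $UMU$. Then \eqref{block} still holds. For each fixed $\tau$ we have applied a volume-preserving linear bijection to $M$, so by Fubini's theorem the new coordinates are again measure-preserving.

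Now append the first column of $M$ to $\tau$, delete the first row and column from $M$, and enlarge $H$ and adjust $B$ accordingly. The query $v$ lies in the span of the first $j+1$ columns of $O$, so $Xv$ is a function of the new $\tau$.
\end{proof}

We call $\tau$ the \textbf{transcript}. For a set $\Omega\subset\Sym_n$, the \textbf{fibre} $\Omega(\tau)\subset\Sym_d$ is the set of $M$ for which the matrix \eqref{block} lies in $\Omega$. If $E$ is an event determined by the transcript, then
\begin{equation}\label{fubini}
\abs{\Omega\cap E}=\int_E\abs{\Omega(\tau)}\,d\tau .
\end{equation}

\subsection{The boundary condition}

It is classical that the symmetric contractions with prescribed first columns form a matrix interval (see Davis, Kahan and Weinberger 1982). Thus $\Omega_n(\tau)$ is an affine copy of $\Omega_d$. We need to know how eigenvalues \emph{below} $-1$ look in the same coordinates.

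\begin{lemma}\label{l.bc}
Fix $\tau$ with $\Omega_n(\tau)$ nonempty. There are an affine bijection $M\mapsto Y$ of $\Sym_d$ and matrices $C(z)\in\Sym_d$ for $z\ge1$, depending only on $\tau$, such that:
\begin{enumerate}[(i)]
\item $X\prec1$ if and only if $Y\prec1$;
\item for $z\ge1$, the matrices $X+z$ and $Y+C(z)$ have the same number of negative eigenvalues and the same number of zero eigenvalues;
\item $C(1)=1$, and $C(z')-C(z)\succeq z'-z$ for $z'\ge z\ge1$.
\end{enumerate}
In particular $X\in\Omega_n$ if and only if $Y\in\Omega_d$.
\end{lemma}

\begin{proof}
As the fibre is nonempty, $-1\prec H\prec1$. Put
\[
R(z)=B(z+H)^{-1}B^T,\qquad R_+=B(1-H)^{-1}B^T,\qquad D=1-\tfrac12\bigl(R(1)+R_+\bigr).
\]
The Schur complements of the upper left blocks in $z+X$ and $1-X$ are $z+M-R(z)$ and $1-M-R_+$. For $z=1$ and $M$ in the fibre both are positive definite, and their sum is $2D$. Hence $0\prec D\preceq1$. Define $Y$ and $C(z)$ by
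\begin{align*}
M&=R(1)-1+D^{1/2}(1+Y)D^{1/2},\\
C(z)&=1+D^{-1/2}\bigl(z-1+R(1)-R(z)\bigr)D^{-1/2}.
\end{align*}
The two Schur complements become $D^{1/2}(Y+C(z))D^{1/2}$ and $D^{1/2}(1-Y)D^{1/2}$. The blocks $z+H$ and $1-H$ are positive definite, so (i) and (ii) follow from Sylvester's law of inertia. For (iii), note that $R(z)$ is nonincreasing in $z$, whence $C(z')-C(z)\succeq(z'-z)D^{-1}\succeq z'-z$.
\end{proof}

\begin{remark}
Before any query is made, $C(z)=z$. If the queries are those of the Lanczos method, then $B$ has rank one and $C(z)$ differs from $z$ only in the direction of the next Lanczos vector. This is a discrete Robin condition at the end of a Jacobi matrix, as in BV. A general algorithm produces a boundary term of higher rank, about which we use only (iii).
\end{remark}

\subsection{Comparison}

\begin{theorem}\label{t.comp}
Consider any algorithm making $t<n$ queries to $X$, and put $d=n-t$. For every event $E$ determined by the seed and the transcript,
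\[
\P(E)\;\le\;\frac{L_n(\gamma+\delta)-L_n(\gamma)}{L_d(\gamma+\delta)-L_d(\gamma)}\,\P'(E)
\;\le\;\Bigl(\frac nd\Bigr)^2e^{t\arcosh(\gamma+\delta)}\,\P'(E).
\]
\end{theorem}

\begin{proof}
The second inequality follows by integrating \eqref{legbound}. For the first we may fix the seed. By \eqref{fubini} and Lemma~\ref{l.vol}, it is enough to show that
\begin{equation}\label{fibres}
\frac{\abs{\Omega_n'(\tau)}}{\abs{\Omega_n(\tau)}}\;\ge\;\frac{\abs{\Omega_d'}}{\abs{\Omega_d}}
\end{equation}
whenever $\Omega_n(\tau)$ is nonempty. An affine map preserves ratios of volumes, so we may work in the coordinate $Y$ of Lemma~\ref{l.bc}. There the unspiked fibre is $\Omega_d$, and we must show that the spiked fibre has volume at least $\abs{\Omega_d'}$.

Consider a matrix $Y$ with one eigenvalue $-\lambda<-1$ and the others, $\mu_2,\dots,\mu_d$, in $(-1,1)$. Write $Y=Y_0-\lambda vv^T$, where $v$ is a unit vector and $Y_0v=0$. By parts (i) and (ii) of Lemma~\ref{l.bc}, the latter with $z=1$, the corresponding $X$ has all its eigenvalues in $(-1,1)$ except for $\lambda_1(X)<-1$.

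To locate $\lambda_1(X)$, observe that $C(z)+Y_0\succ0$ for $z\ge1$ and define
\[
\sigma(z)=\min\bigl\{\ip{f,(C(z)+Y_0)f}:\ \ip{f,v}=1\bigr\}.
\]
Then $Y+C(z)$ is positive definite if $\lambda<\sigma(z)$ and has a negative eigenvalue if $\lambda>\sigma(z)$. We have $\sigma(1)=1$. Every competitor $f$ has norm at least one, so Lemma~\ref{l.bc}(iii) gives $\sigma(z')\ge\sigma(z)+z'-z$ for $z'\ge z$. Thus $\sigma(\gamma)\ge\gamma$ and $\sigma(\gamma+\delta)\ge\sigma(\gamma)+\delta$. It follows that if
\begin{equation}\label{window}
\sigma(\gamma)<\lambda<\sigma(\gamma)+\delta,
\end{equation}
then $X+\gamma$ has a negative eigenvalue while $X+\gamma+\delta\succ0$. In other words $X\in\Omega_n'$.

We now measure the set \eqref{window} using Fact~\ref{f.weyl}. Fix the eigenvectors of $Y$ and the eigenvalues $\mu_2,\dots,\mu_d$; this fixes $v$, $Y_0$ and $\sigma$. The density in $\lambda$ is proportional to $\prod_i(\lambda+\mu_i)$, which is nondecreasing for $\lambda\ge1$. Since $\sigma(\gamma)\ge\gamma$, its integral over the interval \eqref{window} is at least its integral over $(\gamma,\gamma+\delta)$. Integrating the latter over the remaining variables gives exactly $\abs{\Omega_d'}$, and \eqref{fibres} follows.
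\end{proof}

\section{Application to linear systems}\label{s.3}

We now prove Theorems~\ref{t.avg} and~\ref{t.main}. Throughout the section we set
\[
\gamma=\frac{\kappa+1}{\kappa-1}=\cosh\theta,\qquad A=\frac{\gamma+X}{\gamma-1}.
\]
Under $\P$, the matrix $A$ is uniform among those with spectrum in $[1,\kappa]$. Under $\P'$ it is nearly singular. A product with $A$ is equivalent to a product with $X$.

\subsection{The uniform ensemble}

We use a standard bound: if $y$ is uniform on the unit sphere of $\R^n$ with $n\ge2$, and $u$ is a fixed unit vector, then
\begin{equation}\label{ball}
\P\bigl(\abs{\ip{y,u}}\le s\bigr)\le s\sqrt n\qquad\text{for }s>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.avg}]
We may take $\norm b=1$. Extend the algorithm by making its output $x$ a final query, for a total of $t+1<n$. The event
\[
E=\{\norm{b-Ax}\le\e,\ \norm x\le1+\e\}
\]
is then determined by the seed and the transcript. Under $\P$ we have $A\succeq1$, so the second condition follows from the first and $\P(E)$ is the probability to be bounded.

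Under $\P'$, let $y$ be a unit eigenvector for $\lambda_1(X)$. By orthogonal invariance it is uniform on the sphere, up to sign, and it satisfies $\norm{Ay}\le\delta/(\gamma-1)$. On $E$ we have
\[
\abs{\ip{y,b}}\le\norm{b-Ax}+\abs{\ip{Ay,x}}\le\e+\frac{\delta(1+\e)}{\gamma-1}.
\]
By \eqref{ball}, $\P'(E)$ is at most $\sqrt n$ times the right-hand side. Apply Theorem~\ref{t.comp} with $t+1$ queries and let $\delta\downarrow0$.
\end{proof}

\subsection{Filtering}

Theorem~\ref{t.avg} already gives the sharp constant when $\log(1/\e)$ is much larger than $\log\kappa$. To remove this restriction we replace the factor $\sqrt n$ by $\sqrt{n\theta}$, at the price of about $1/\theta$ further products. The first step is an estimate on the resolvent.

\begin{lemma}\label{l.res}
For a fixed unit vector $u$ we have $\E\ip{u,A^{-1}u}\le\theta/\sqrt2$ under $\P$.
\end{lemma}

\begin{proof}
The unordered eigenvalues $x_1,\dots,x_n$ of $X$ have density proportional to $\Delta(x)$ on $[-1,1]^n$. The function
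\[
f(x)=\frac{1-x^2}{\gamma+x}=\gamma-x-\frac{\gamma^2-1}{\gamma+x}
\]
vanishes at $\pm1$, so $\sum_i\partial_i\bigl(f(x_i)\Delta(x)\bigr)$ integrates to zero. That is,
\[
0=\E\Bigl[\sum_if'(x_i)+\sum_{i<j}\frac{f(x_i)-f(x_j)}{x_i-x_j}\Bigr]
=\E\sum_{i\le j}\Bigl(\frac{\gamma^2-1}{(\gamma+x_i)(\gamma+x_j)}-1\Bigr).
\]
It follows that $\E\bigl(\tr(\gamma+X)^{-1}\bigr)^2\le n(n+1)/(\gamma^2-1)\le2n^2/(\gamma^2-1)$. By orthogonal invariance and Cauchy--Schwarz,
\[
\E\ip{u,A^{-1}u}=\frac{\gamma-1}n\E\tr(\gamma+X)^{-1}\le\sqrt2\,\sqrt{\frac{\gamma-1}{\gamma+1}}=\sqrt2\tanh\frac\theta2\le\frac\theta{\sqrt2}.\qedhere
\]
\end{proof}

The second step uses the familiar smoothing polynomial of Chebyshev type.

\begin{lemma}\label{l.filter}
Let $\ell=\lceil1/\theta\rceil$ and let $u$ be a unit vector. There is an algorithm with $Q(n,\kappa,\e)+\ell$ products whose output $x'$ satisfies
\[
\norm{u-Ax'}^2\le\e^2\ip{u,A^{-1}u}
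\]
with probability at least $2/3$, for every $A\in\Sym_n$ with spectrum in $[1,\kappa]$.
\end{lemma}

\begin{proof}
Define a polynomial $p$ of degree $\ell$ by
\[
p(\kappa\sin^2\phi)=\frac{\sin(2\ell+1)\phi}{(2\ell+1)\sin\phi}.
\]
Since $p(0)=1$, we may write $p(s)=1-s\,g(s)$ with $g$ of degree $\ell-1$. By \eqref{theta} we have $\theta\le2/(\sqrt\kappa-1)$, so $2\ell+1\ge\sqrt\kappa$ and $s\,p(s)^2\le1$ on $[0,\kappa]$. Therefore $\norm{p(A)r}^2\le\ip{r,A^{-1}r}$ for every vector $r$.

For the energy criterion, run an optimal algorithm with $b=u$ to obtain $x$. With $\ell$ more products compute $r=u-Ax$ and $x'=x+g(A)r$. Then $u-Ax'=p(A)r$, and success means that $\ip{r,A^{-1}r}\le\e^2\ip{u,A^{-1}u}$.

For the residual criterion, first use $\ell$ products to compute $g(A)u$ and $b=p(A)u$. Run an optimal algorithm on this $b$ to obtain $x$, and put $x'=g(A)u+x$. Then $u-Ax'=b-Ax$, and success gives $\norm{b-Ax}^2\le\e^2\norm{p(A)u}^2\le\e^2\ip{u,A^{-1}u}$.
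\end{proof}

\subsection{Choice of dimension}

The complexity is nondecreasing in $\kappa$. It is also nondecreasing in $n$: given a smaller system, one may solve the system with matrix $A\oplus1$ and right-hand side $b\oplus0$ and discard the extra coordinates. We are therefore free to place the hard input in a dimension only slightly larger than the number of products.

\begin{proposition}\label{p.lower}
Let $m=Q(n,\kappa,\e)+2\lceil1/\theta\rceil+1$. If $m\le n$, then
\[
\e\ge\tfrac12(m\theta)^{-5/2}e^{-m\theta}.
\]
\end{proposition}

\begin{proof}
Put $\ell=\lceil1/\theta\rceil$ and work in dimension $m$, with $A$ uniform and $u$ a fixed unit vector. Since $Q(m,\kappa,\e)\le Q(n,\kappa,\e)$, the algorithm of Lemma~\ref{l.filter} needs at most $m-\ell-1$ products. By Lemma~\ref{l.res} and Markov's inequality, $\ip{u,A^{-1}u}\le5\theta$ with probability at least $5/6$. Hence $\norm{u-Ax'}\le\e\sqrt{5\theta}$ with probability at least $1/2$. Theorem~\ref{t.avg} now gives
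\[
\frac12\le\sqrt m\,\Bigl(\frac m\ell\Bigr)^2e^{(m-\ell)\theta}\,\e\sqrt{5\theta}\le\frac{\sqrt5}e\,(m\theta)^{5/2}e^{m\theta}\e,
\]
where we used $\ell\theta\ge1$ twice. Finally $\sqrt5<e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The conjugate gradient and minimal residual methods reach relative error $2e^{-t\theta}$ in the respective criteria with $t$ products, and $n$ products determine $A$. This gives the upper bound.

For the lower bound, note that $\theta(\kappa)$ decreases from $\infty$ to $0$ as $\kappa$ increases. Since $\Lambda/N\ge\theta$, we may decrease $\kappa$ until $\theta=\Lambda/N$. This leaves $N$ unchanged and does not increase $Q$. Let $m$ be as in Proposition~\ref{p.lower}, and suppose that $m\theta\le\Lambda-3\log\Lambda$. Then $m\le N\le n$, and the proposition yields
\[
\e\ge\tfrac12\Lambda^{-5/2}\Lambda^3e^{-\Lambda}=\tfrac12\sqrt\Lambda\,\e,
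\]
which is impossible for $\Lambda>4$. Therefore
\[
Q\ge m-\frac2\theta-3\ge\frac{\Lambda-3\log\Lambda-2}\theta-3=\Bigl(1-\frac{3\log\Lambda+2}\Lambda\Bigr)N-3.\qedhere
\]
\end{proof}

\section{Connection with level repulsion}\label{s.4}

We turn to Theorem~\ref{t.eig}. The spiked ensemble is now the input, and we compare it with matrices that have two spikes close together. If an algorithm has found the eigenvector, then the part of the matrix it has not seen can be changed so that the lowest eigenvalue becomes almost double. Such matrices are rare because of the Vandermonde factor.

In this section $\gamma=\cosh\theta$ and $\delta=(\gamma-1)/2n$.

\begin{proposition}\label{p.eig}
Let $n\ge2$, and let $v$ be a unit vector returned by an algorithm with at most $n-2$ products. Let $y$ be the lowest eigenvector of $X$. Then
\[
\P'\bigl(\sin\angle(v,y)\le\e\bigr)\le\frac{450\,n^3e^{n\theta}}{\gamma-1}\,\e .
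\]
\end{proposition}

\begin{proof}
Put $\eta=3\gamma\e$. We may assume that $2\eta\le\delta$, since otherwise the right-hand side exceeds one. Fix the seed, and add queries so that there are exactly $n-1$ of them, with $v$ among them. In Lemma~\ref{l.house} the block $M$ is then a single number $s$. For a fixed transcript we may write $X_s=X_0+s\,ww^T$, where $w$ is a unit vector orthogonal to $v$.

Let $a=\ip{v,Xv}$. On $\Omega_n'$ the spectrum lies in an interval of length $\gamma+\delta+1\le3\gamma$. Hence $\sin\angle(v,y)\le\e$ implies $\norm{Xv-\lambda_1v}\le\eta$, which in turn implies the event
\[
E=\{\norm{Xv-av}\le\eta,\ \ -\gamma-\delta<a<-\gamma+\eta\}.
\]
This event is determined by the transcript. We compare it with the set
\[
\Omega''=\{X:\ \lambda_1,\lambda_2\in[-\gamma-2\delta,-\gamma+\delta],\ \ \lambda_2-\lambda_1\le3\eta,\ \ -1<\lambda_i<1\text{ for }i\ge3\}.
\]

\emph{Fibres.} Let $\tau\in E$ and suppose that $X_{s_0}\in\Omega_n'$. Let $\widetilde X_s$ be the compression of $X_s$ to $v^\perp$, and let $\nu(s)$ be its lowest eigenvalue. The function $\nu$ is nondecreasing and $1$-Lipschitz, and it tends to $-\infty$ as $s\to-\infty$. For every $s$, the matrix $X_s$ is within $\eta$ of $a\oplus\widetilde X_s$ in operator norm, so their ordered eigenvalues differ by at most $\eta$. In particular
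\[
\max\{a,\nu(s_0)\}\ge\lambda_2(X_{s_0})-\eta>-1-\eta\ge-\gamma+\eta>a.
\]
Thus $\nu(s_0)>a$, and there is $s_1<s_0$ with $\nu(s_1)=a$.

For $s\in(s_1-\eta,s_1)$ we have $a-\eta\le\nu(s)\le a$, so the two lowest eigenvalues of $X_s$ lie in $[a-2\eta,a+\eta]$. By interlacing for a negative rank one perturbation, the others lie between $\lambda_2(X_{s_0})$ and $\lambda_n(X_{s_0})$. Hence $X_s\in\Omega''$, and $\abs{\Omega''(\tau)}\ge\eta$. Since $s=\ip{w,X_sw}$, we also have $\abs{\Omega_n'(\tau)}\le3\gamma$. By \eqref{fubini},
\begin{equation}\label{double}
\P'(E)\le\frac{3\gamma}\eta\,\frac{\abs{\Omega''}}{\abs{\Omega_n'}}=\frac1\e\,\frac{\abs{\Omega''}}{\abs{\Omega_n'}}.
\end{equation}

\emph{Volumes.} For $-1<\xi_1<\dots<\xi_{n-2}<1$ put $p(x)=\prod_i(\xi_i-x)$, and let
\[
I=c_n\int\Delta(\xi)\,p(-\gamma)^2\,d\xi,
\]
the integral being over all such $\xi$. On $[-\gamma-2\delta,-\gamma+\delta]$ we have $0\le p\le(1+1/n)^{n-2}p(-\gamma)\le e\,p(-\gamma)$. The integral of $\lambda_2-\lambda_1$ over the pairs allowed in $\Omega''$ is at most $3\delta\cdot9\eta^2/2$. Fact~\ref{f.weyl} therefore gives
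\[
\abs{\Omega''}\le\tfrac{27}2e^2\,\delta\eta^2I\le100\,\delta\eta^2I .
\]
For $\Omega_n'$, single out one of the $n-1$ eigenvalues in $(-1,1)$ and call it $x$. Then
\begin{align*}
\abs{\Omega_n'}&=\frac{c_n}{n-1}\int\Delta(\xi)\int_{-1}^1\int_\gamma^{\gamma+\delta}(z+x)\,p(-z)\abs{p(x)}\,dz\,dx\,d\xi\\
&\ge\frac{\delta(\gamma-1)}n\,c_n\int\Delta(\xi)\,p(-\gamma)\int_{-1}^1\abs{p(x)}\,dx\,d\xi .
\end{align*}
Expand $p$ in Legendre polynomials, and use $\abs{L_k}\le1$ on $[-1,1]$ together with \eqref{legbound}. This gives
\[
p(-\gamma)=\sum_{k=0}^{n-2}\frac{2k+1}2L_k(-\gamma)\int_{-1}^1pL_k\;\le\;\frac{n^2}2e^{(n-2)\theta}\int_{-1}^1\abs p .
\]
Hence $\abs{\Omega_n'}\ge2\delta(\gamma-1)n^{-3}e^{-(n-2)\theta}I$. Substituting both estimates in \eqref{double}, we obtain
\[
\P'(E)\le\frac{50\,\eta^2n^3e^{(n-2)\theta}}{\e(\gamma-1)}=\frac{450\,\gamma^2n^3e^{(n-2)\theta}}{\gamma-1}\,\e,
\]
and it remains to note that $\gamma\le e^\theta$.
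\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.eig}]
For the upper bound, let $u$ be uniform on the sphere and return the direction of $T_t(X)u$, where $T_t$ is the Chebyshev polynomial. By \eqref{ball}, $\abs{\ip{u,y}}\ge1/(3\sqrt n)$ with probability at least $2/3$. We have $\abs{T_t}\le1$ on $[-1,1]$ and $\abs{T_t(\lambda_1)}\ge e^{t\theta}/2$, so the tangent of the angle is then at most $6\sqrt n\,e^{-t\theta}$. Also $n$ products always suffice.

For the lower bound, increasing $\theta$ only shrinks the class of inputs, so we may assume that $\theta=\Lambda/N$. Then $\theta\ge1/n$ and $\gamma-1\ge\theta^2/2\ge1/(2n^2)$. Let $m=Q_{\mathrm{eig}}(n,\theta,\e)+2$. If $m>n$ there is nothing to prove. Otherwise, apply an optimal algorithm to $X\oplus0$ with $X\in\Omega_m'$, and keep the first $m$ coordinates of the output. This does not increase the angle with the eigenvector. Proposition~\ref{p.eig} in dimension $m$ gives
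\[
\tfrac23\le900\,n^5e^{m\theta}\e .
\]
Thus $m\theta\ge\Lambda-5\log n-8$, which is the stated bound.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGZ} Anderson, G. W., Guionnet, A. and Zeitouni, O. (2010). \emph{An Introduction to Random Matrices}. Cambridge University Press.

\bibitem{Ao} Aomoto, K. (1987). Jacobi polynomials associated with Selberg integrals. \emph{SIAM J. Math. Anal.} 18, 545--549.

\bibitem{BN} Bakshi, A. and Narayanan, S. (2023). Krylov methods are (nearly) optimal for low-rank approximation. \emph{Proc. FOCS 2023}.

\bibitem{BV} Bloemendal, A. and Vir\'ag, B. (2013). Limits of spiked random matrices I. \emph{Probab. Theory Related Fields} 156, 795--825.

\bibitem{BHSW} Braverman, M., Hazan, E., Simchowitz, M. and Woodworth, B. (2020). The gradient complexity of linear regression. \emph{Proc. COLT 2020}. arXiv:1911.02212.

\bibitem{Ch} Chewi, S., de Dios Pont, J., Li, J., Lu, C. and Narayanan, S. (2024). Query lower bounds for log-concave sampling. \emph{J. ACM} 71.

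\bibitem{Chou} Chou, A. W. (1987). On the optimality of Krylov information. \emph{J. Complexity} 3, 26--40.

\bibitem{DKW} Davis, C., Kahan, W. M. and Weinberger, H. F. (1982). Norm-preserving dilations and their applications to optimal error bounds. \emph{SIAM J. Numer. Anal.} 19, 445--469.

\bibitem{DEM} Derezi\'nski, M., Epperly, E. N. and Meyer, R. A. (2026). The matrix-vector complexity of $Ax=b$. \emph{Proc. COLT 2026}, PMLR 336, 1737--1770. arXiv:2602.04842.

\bibitem{Do} Dorn, Y., Dvinskikh, D., Loginov, T., Osmanov, O., Shestakov, A., Tupitsa, N. and Gasnikov, A. (2026). Lower bounds for gradient-free convex optimization and convex-concave saddle-point problems. arXiv:2610.00345.

\bibitem{Gr} Greenbaum, A. (1997). \emph{Iterative Methods for Solving Linear Systems}. SIAM.

\bibitem{HS} Hestenes, M. R. and Stiefel, E. (1952). Methods of conjugate gradients for solving linear systems. \emph{J. Res. Nat. Bur. Standards} 49, 409--436.

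\bibitem{KW} Kuczy\'nski, J. and Wo\'zniakowski, H. (1992). Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. \emph{SIAM J. Matrix Anal. Appl.} 13, 1094--1122.

\bibitem{Ne} Nemirovsky, A. S. (1992). Information-based complexity of linear operator equations. \emph{J. Complexity} 8, 153--175.

\bibitem{NY} Nemirovsky, A. S. and Yudin, D. B. (1983). \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley.

\bibitem{Sa} Saad, Y. (1980). On the rates of convergence of the Lanczos and the block-Lanczos methods. \emph{SIAM J. Numer. Anal.} 17, 687--706.

\bibitem{Sh} Shamir, O. (2026). A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874.

\bibitem{Si} Simchowitz, M. (2018). On the randomized complexity of minimizing a convex quadratic function. arXiv:1807.09386.

\bibitem{SER} Simchowitz, M., El Alaoui, A. and Recht, B. (2018). Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. \emph{Proc. STOC 2018}.

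\bibitem{Sz} Szeg\H o, G. (1975). \emph{Orthogonal Polynomials}, 4th ed. American Mathematical Society.

\bibitem{TW} Traub, J. F. and Wo\'zniakowski, H. (1984). On the optimal solution of large linear systems. \emph{J. ACM} 31, 545--559.

\bibitem{Tr} Trotter, H. F. (1984). Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H o. \emph{Adv. Math.} 54, 67--82.

\bibitem{WF} Wu, W. and Fang, C. (2026). Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095.

\end{thebibliography}

\end{document}
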